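\documentclass[onecolumn,amsmath,amssymb]{revtex4}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\pf}{\noindent\textit{Proof.}\ }
\newcommand{\epf}{\hfill$\square$\medskip}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\UK}{U_{\rm K}}
\newcommand{\Uc}{U_{\circ}}
\newcommand{\bP}{\bar\Pi}

\begin{document}

\title{Dynamical Localization of the Kicked Rotor under Additional Smooth Driving}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the quantum Kicked Rotor when a smooth potential, oscillating at
frequencies incommensurate with the kicks, is added to the Hamiltonian. For one
additional frequency we prove that Dynamical Localization (DL) is permanent.
For almost every pair of periods, the quasienergy spectrum is pure point, and
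the energy and all higher moments of the momentum stay bounded for all times.
Neither the kicks nor the smooth term are assumed to be small, so there is no
critical strength. In particular, a rotor driven by two incommensurate trains
of pulses localizes even if one train consists of exact delta kicks, provided
that the other is smooth. For any finite number of additional frequencies we
prove that the energy grows more slowly than every power of time, which
excludes diffusion. All results are analytical.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The energy of a periodically kicked quantum rotor saturates, although its
classical counterpart diffuses \cite{CCI79,FGP82,Izrailev}. This effect,
Dynamical Localization (DL), is sensitive to a second driving frequency. In
cold atoms, an incommensurate second train of pulses removes it on the time
scale of the experiment \cite{Ringot}, and kicks modulated with two further
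frequencies show an Anderson transition \cite{CGS89}. Abal \textit{et al.}
\cite{Abal} asked whether a second frequency destroys DL or only postpones it.
From simulations and a count of the relevant harmonics, they concluded that two
trains of delta kicks give unlimited diffusion, while two trains of smooth
pulses of width $\sigma$ localize after a time of order $\sigma^{-2}$. When only
one frequency is impulsive they reported a transition at a critical strength,
their example being a rotor with modulated kicks.

The rigorous results that we know of concern either periodic kicks or smooth
driving. For the periodic Kicked Rotor, Bourgain \cite{Bou02} proved
localization for weak kicks. Shi and Wen \cite{ShiWen} recently proved
localization at all couplings for the nearest-neighbor tangent model proposed in
\cite{FGP82}, and bounded quadratic skew-shift potentials are treated in
\cite{skew}. For smooth quasiperiodic driving without kicks, KAM theory gives
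bounded energy at small amplitude \cite{BG01,EK09}, and at arbitrary amplitude
the energy grows more slowly than any power of time \cite{Bou99a,Bou99b}. The
latter bounds use the rapid decay of the harmonics of the drive, which a train
of delta kicks does not have.

In this work we treat kicks and smooth incommensurate driving together, both of
arbitrary strength. With two frequencies in all, we prove that the energy is
bounded for almost every choice of the periods. With more frequencies, we prove
that it grows more slowly than any power of time. The dynamics takes place on a
lattice of two or more dimensions, labeled by the momentum and by the harmonics
of the smooth drive. Our approach is to show that the flux across a cut of this
lattice vanishes, one direction at a time, and to turn this into barriers that
confine the wavefunction.

In Section~\ref{sec:model} we introduce the system, state the results and derive
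the quantum map. Section~\ref{sec:1d} contains two general properties of
one-dimensional maps, which are applied to the periodic Kicked Rotor in
Section~\ref{sec:per}. In Section~\ref{sec:multi} we construct barriers in
momentum for any number of frequencies. In Section~\ref{sec:two} we add barriers
in the harmonic number and obtain DL for two frequencies. Our conclusions, and
the cases that remain open, are given in Section~\ref{sec:concl}.

\section{Kicked Rotor with smooth driving}
\label{sec:model}

We consider the Hamiltonian
\begin{equation}
H=\frac{P^2}{2I}+V(\theta)\sum_{m=1}^{\infty}\delta(t-mT)
+W(\theta,\,2\pi t/T,\,x+\omega t).
\label{ham}
\end{equation}
Here $\omega\in\mathbb{R}^d$ is the vector of additional frequencies and
$x\in\mathbb{T}^d$ contains their initial phases. The potentials $V$ and $W$ are
arbitrary real $C^\infty$ functions, $2\pi$-periodic in each variable. The choice
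$V=K_1\cos\theta$, $W=K_2f_2(t)\cos\theta$, with $f_2$ a periodic train of
Gaussian pulses, is the two-frequency rotor of \cite{Abal} with one pulse width
set to zero. Their rotor with two smooth trains corresponds to $V=0$. We use
units with $\hbar=I=1$, so that the kinetic energy is $\|P\psi(t)\|^2/2$. We also
take $W$ to have zero average over $\theta$. The average only contributes a
global phase, which is quasiperiodic for almost all frequencies.

\begin{theorem}\label{th:1}
Let $d=1$. For Lebesgue almost every $(T,\omega)$, the Floquet operator $U$ of
Eq.~(\ref{map}) has pure point spectrum, and
\[
\sup_{t\ge0}\|P^r\psi(t)\|<\infty
\]
for every phase $x$, every smooth initial state and every integer $r\ge1$.
Moreover, the sequence $\psi(mT)$ is almost periodic.
\end{theorem}

\begin{theorem}\label{th:2}
Let $d\ge1$. For Lebesgue almost every $(T,\omega)$, and for every phase $x$,
smooth initial state, integer $r\ge1$ and $\epsilon>0$, there is a constant $C$
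such that $\|P^r\psi(t)\|\le C(1+t)^\epsilon$ for all $t\ge0$.
\end{theorem}

Some periods must be excluded. For instance, if $W=0$, $T=4\pi$ and $V$ is not
constant, the energy grows as $t^2$ \cite{Izrailev}.

From now on time is measured in units of $T$, and the parameters are $s=T/2$ and
$\alpha=\omega T$. It suffices to let $(s,\alpha)$ vary in a compact box on which
$s>0$. Writing the solution with phase $x$ as $\psi(t)=\Psi(t;\theta,x+\alpha t)$,
we find that between kicks $\Psi$ evolves with the time-periodic Hamiltonian
\[
h(t)=sn^2+\alpha\cdot k+w(t),\qquad w(t)=2sW(\theta,2\pi t,x),
\]
where $n=-i\partial_\theta$ and $k=-i\partial_x$. If $\Phi(t)$ is the propagator of
$h(t)$, the quantum map over one period is
\begin{equation}
U=e^{-iV}\Phi(1).
\label{map}
\end{equation}
For $W=0$ it reduces to $\Uc=e^{-i\alpha\cdot k}\UK$, where $\UK=e^{-iV}e^{-isn^2}$
is the map of the periodic Kicked Rotor.

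In the Fourier representation these operators act on the lattice of sites
$X=(n,k)\in\mathbb{Z}^{1+d}$. We use the maximum norm $|X|$ and write
$\br{X}=1+|X|$. The site vectors are $\delta_X$, and $1_\Lambda$ is the projection
on a set $\Lambda$ of sites. The trace and Hilbert--Schmidt norms are
$\|\cdot\|_1$ and $\|\cdot\|_2$, and $O(R^{-\infty})$ means $O(R^{-M})$ for every
$M$. Lebesgue measure on a torus is normalized to one.

Let $\cA_j$ be the class of operators such that
\[
|A(X,X')|\le C_M\br{n}^{-j}\br{X-X'}^{-M}\quad\text{for every }M.
\]
Then $\cA_i\cA_j\subset\cA_{i+j}$, and multiplication by a smooth function
belongs to $\cA_0$. The norms $\sum_Y\br{Y}^M\sup_X|A(X,X+Y)|$ are
submultiplicative, so exponentials and Dyson series converge in $\cA_0$. In
particular $U\in\cA_0$.

The smooth drive has little effect at high momentum. We express this through a
change of frame of the type used by Howland \cite{Howland}.

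\begin{lemma}\label{l:frame}
There is a unitary $\Omega\in1+\cA_1$, commuting with translations in $k$, such
that $\Omega U\Omega^*-\Uc\in\cA_2$. In particular, $U-\Uc\in\cA_1$.
\end{lemma}

\pf
For $A\in\cA_j$, let $\Gamma A$ have the entries $A(X,X')/[s(n^2-n'^2)]$ when
$n^2\ne n'^2$, and zero otherwise. Then $\Gamma A\in\cA_{j+1}$, and $\Gamma A$ is
anti-Hermitian if $A$ is Hermitian. If $A$ vanishes for $n=n'$, then
$[sn^2,\Gamma A]$ differs from $A$ only by the entries with $n'=-n$, which form an
operator in every $\cA_i$.

Put $S_1=\Gamma w$. Replacing $n+n'$ by $2n$ in the denominator shows that, modulo
$\cA_2$, $S_1$ is $1/n$ (taken as zero at $n=0$) times multiplication by a smooth
function. Hence $[S_1,f]\in\cA_2$ for every smooth $f(\theta,x)$. Next put
$B=i\dot S_1+[S_1,\alpha\cdot k]\in\cA_1$ and $S=S_1+\Gamma B$. Modulo $\cA_2$ we
have $[S,sn^2]=-w-B$, while $[S,w]$ and $[S,B]$ belong to $\cA_2$. Expanding the
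exponentials,
\[
e^{S}he^{-S}+i(\partial_te^{S})e^{-S}
=h+[S,sn^2]+B=sn^2+\alpha\cdot k\pmod{\cA_2}.
\]
Since $S(1)=S(0)$, the operator $\Omega=e^{S(0)}$ satisfies
$\Omega\Phi(1)\Omega^*=e^{-i(sn^2+\alpha\cdot k)}$ modulo $\cA_2$. Finally,
$[S_1,e^{-iV}]\in\cA_2$ gives $\Omega e^{-iV}\Omega^*=e^{-iV}$ modulo $\cA_2$.
\epf

We call a unit vector $v$ an \textit{$\epsilon$-mode} of $U$ at $z$ if
$\|(U-z)v\|\le\epsilon$. For a finite set $\Lambda$, let $U^\Lambda$ be the unitary
matrix obtained by restricting $V$ and $h(t)$ to $\Lambda$ in Eq.~(\ref{map}). The
Dyson series of $U$ and $U^\Lambda$ differ only by paths that leave $\Lambda$.
Therefore, if an $\epsilon$-mode at $z$ is supported at distance $\rho$ from the
complement of $\Lambda$, then $U^\Lambda$ has an eigenvalue within
$\epsilon+O(\rho^{-\infty})$ of $z$. For $\Uc$, which conserves $k$, this margin is
needed only in the $n$ direction. As in \cite{BG00,ShiWen}, we exclude
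coincidences between distant regions by varying the parameters.

\begin{lemma}\label{l:res}
Let $\varphi(X)$ be either $\pm k_j$ or $\pm n^2$. Suppose that
$a\le\varphi(X_2)-\varphi(X_1)\le b$ for all $X_1\in\Lambda_1$ and $X_2\in\Lambda_2$,
with $a\ge1$ in the first case and $a\ge1+8\sup|W|$ in the second. Then the
parameters $(s,\alpha)$ for which the spectra of $U^{\Lambda_1}$ and $U^{\Lambda_2}$
come within $\epsilon$ of each other have measure at most
$C|\Lambda_1||\Lambda_2|\,\epsilon\,b/a$.
\end{lemma}

\pf
We vary $\alpha_j$ in the first case and $s$ in the second. The eigenphases can be
labeled so as to be analytic in this parameter \cite{Kato}. Their derivatives are
time averages of expectation values of $k_j$, or of $n^2+2W$. Each of the
$|\Lambda_1||\Lambda_2|$ differences of eigenphases is thus monotonic, with speed
between $a/2$ and $2b$. It passes at most $Cb$ times near a multiple of $2\pi$,
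each time on an interval of length at most $C\epsilon/a$.
\epf

\section{One-dimensional maps}
\label{sec:1d}

In this section $U$ is a general operator. Suppose first that it is unitary, on
a separable Hilbert space, and let $\Pi$ and $\bP=1-\Pi$ be the orthogonal
projections on the two sides of a cut. The transfer across the cut in $m$ steps
is described by
\begin{equation}
D_m=U^{-m}\Pi U^m-\Pi=\sum_{j=0}^{m-1}U^{-j}D_1U^j .
\label{Dm}
\end{equation}
If $D_1$ is of trace class, $\|D_m\|_1$ is subadditive, and we define the
\textit{flux} $g=\lim_m\|D_m\|_1/m$. A small flux provides an almost conserved
cutoff, since the time average of $\Pi$ satisfies
\begin{equation}
\chi=\frac1m\sum_{j=0}^{m-1}U^{-j}\Pi U^j,\qquad
\|[U,\chi]\|_1=\frac{\|D_m\|_1}{m}.
\label{avg}
\end{equation}

We will also use the quantity
$\cE_m=-\Tr\log(1-D_m^2)=\sum_{j\ge1}\|D_m^j\|_2^2/j$, which may be infinite. The
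series shows that it is lower semicontinuous under strong convergence of $D_m$.
We have $1-D_m^2=|\bP U^m\bP|^2\oplus|\Pi U^m\Pi|^2$, and complementary minors of a
unitary matrix have equal modulus. Thus, in finite dimension,
\begin{equation}
\cE_m=-4\log|\det(\bP U^m\bP)|,
\label{det}
\end{equation}
where the determinant is taken on the range of $\bP$.

Our first property is that, in a sufficiently homogeneous system, a nonzero flux
requires almost perfect transmission. It is an analog of the absence of
reflection in absolutely continuous spectrum \cite{Remling}. The first half of
the proof is a form of Voiculescu's relation between spectral multiplicity and
almost commuting cutoffs \cite{Voiculescu}. The second half is a dimension count
in the spirit of \cite{Landau}.

\begin{lemma}\label{l:flux}
Suppose that there are Hermitian trace class operators $F_j$, converging
strongly to the identity, with $\limsup_j\|[U,F_j]\|_1\le2g$. Then, for every
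$\eta\in(0,1)$, at least $gm-o(m)$ singular values of $D_m$ exceed $1-\eta$. In
particular, $g>0$ implies $\cE_m/m\to\infty$.
\end{lemma}

\pf
We may assume $g>0$. By the spectral theorem and inner regularity of measures,
the space is an orthogonal sum of cyclic subspaces of $U^{-1}$, with generators
$e_l$, of the following kind. The spectral measure of $e_l$ is carried by a
compact set $K_l$, and either $|K_l|=0$ or it is Lebesgue measure restricted to
$K_l$. We first show that
\begin{equation}
\sum_l|K_l|\le g.
\label{mult}
\end{equation}
Let $F$ be one of the $F_j$. The operator $U^{-1}FU-F$ has zero trace, so its
positive part $F'$ has trace $\|[U,F]\|_1/2$. For $0\le j<m$,
\[
U^{-j}FU^j\le B:=|F|+\sum_{i=0}^{m-1}U^{-i}F'U^i .
\]
The vectors $U^{-j}e_l$, with $j\in\mathbb{Z}$ and $|K_l|>0$, satisfy Bessel's
inequality. Taking expectation values in those with $0\le j<m$, and summing over
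any finite set of such $l$, we get
\[
m\sum_l\langle e_l,Fe_l\rangle\le\Tr B=\|F\|_1+\tfrac m2\|[U,F]\|_1 .
\]
We let $m\to\infty$ and then $F\to1$. Since $\|e_l\|^2=|K_l|$, this gives
Eq.~(\ref{mult}).

Now fix a small $\epsilon>0$. Up to an error $\epsilon$ in trace norm, $D_1$ is a
finite sum of rank one operators, with ranges spanned by vectors $U^ie_l$,
$l\le l_0$. For $0\le j<m$ we have the interpolation formula
\[
z^j=\sum_{\zeta^m=1}\zeta^jp_\zeta(z),\qquad
p_\zeta(z)=\frac1m\sum_{i=0}^{m-1}(z/\zeta)^i,\qquad
|p_\zeta(z)|\le\frac{2}{m|z-\zeta|}\quad(|z|=1).
\]
Let $Q$ project on the span of the vectors $p_\zeta(U^{-1})e_l$ with $l\le l_0$ and
$\mathrm{dist}(\zeta,K_l)\le\rho$. By Eq.~(\ref{mult}), we can fix $\rho$ so small
that $Q$ has rank at most $(g+\epsilon)m$ for large $m$. Parseval's identity,
applied to the omitted roots of unity, gives
\[
\sum_{j=0}^{m-1}\|(1-Q)U^{-j}e_l\|^2\le4\|e_l\|^2/\rho^2 .
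\]
Equation~(\ref{Dm}) then yields $\|(1-Q)D_m\|_1\le\epsilon m+O(\sqrt m)$, so that
\[
\|D_m\|_1\le\sqrt{(g+\epsilon)m}\,\|D_m\|_2+\epsilon m+O(\sqrt m).
\]
As $\epsilon$ is arbitrary, $\|D_m\|_2^2\ge gm-o(m)$. The singular values
$\sigma_i\in[0,1]$ of $D_m$ therefore satisfy $\sum\sigma_i=gm+o(m)$ and
$\sum\sigma_i(1-\sigma_i)=o(m)$. Those not exceeding $1-\eta$ contribute $o(m)$ to
the first sum, and each of the others contributes at most one.
\epf

The second property turns a small flux into barriers. Let $U$ now be a
contraction on $\ell^2(\mathbb{Z};\mathbb{C}^q)$, with position $y$, and let $\Pi$
project on $y>0$. Put $U_\xi=Ue^{-i(\vartheta+\beta y)}$. We assume that a
translation by one site changes $U_\xi$ into $U_{\mathsf{T}\xi}$, in one of two ways:
\begin{itemize}
\item[(i)] $\xi=(\vartheta,\beta)\in\mathbb{T}^2$ and
$\mathsf{T}\xi=(\vartheta+\beta+s,\,\beta+2s)$;
\item[(ii)] $\beta=0$, $\xi=\vartheta\in\mathbb{T}$ and $\mathsf{T}\xi=\vartheta+\alpha$.
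\end{itemize}
In case (i) we require $s$ to be \textit{Diophantine}, meaning that
$\mathrm{dist}(js,2\pi\mathbb{Z})\ge c/j^2$ for some $c>0$ and all $j\ge1$. In case
(ii) we require the same of $\alpha$. Almost all numbers have this property.
Finally, we assume that there are cutoffs $\chi_\beta$, continuous in $\beta$, such
that for all $M$
\begin{gather}
\|U(y,y')\|\le C_M\br{y-y'}^{-M},\qquad
\|(\chi_\beta-\Pi)(y,y')\|\le C_M(\br{y}+\br{y'})^{-M},\label{hyp1}\\
\int\|[U_\xi,\chi_\beta]\|_1\,d\xi\le c_0 .\label{hyp2}
\end{gather}
Here $c_0>0$ is a small absolute constant, fixed in the proof below.

\begin{lemma}\label{l:bar}
For every $M\ge1$ there is an $\ell_0$, depending only on $M$, on $c$ and on the
constants in Eq.~(\ref{hyp1}), with the following property. Let
$\ell\ge\max(q,\ell_0)$ be an integer, let $|z|=1$, and let $X$ label a basis vector
at position $y_X$. Then there is a unit vector $v$, supported in
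$\cI=\{|y-y_X|\le\ell^{300}\}$, such that for all square summable $u$
\begin{equation}
|\langle v,(U-z)v\rangle|\,|u(X)|\le3\|1_\cI(U-z)u\|+\ell^{-M}\|u\|.
\label{mode}
\end{equation}
\end{lemma}

If $U$ is a unitary operator $\tilde U$, or its restriction to a subspace, then
$\|(\tilde U-z)v\|^2\le2|\langle v,(U-z)v\rangle|$. Thus an approximate solution
that is not too small at $X$ produces an accurate mode near $X$. The proof uses a
fractional moment bound of the kind employed for random operators \cite{AENSS},
and the observation that in one dimension a single good box is a barrier
\cite{JL}.

\medskip
\pf
Put $\epsilon=\ell^{-M-1}$, $\lambda=(1-\epsilon)\bar z$, $G=(1-\lambda U)^{-1}$ and
$\rho=\lfloor\sqrt\ell\rfloor$. The main task is to show that
\begin{equation}
\|(1-1_\cI)G^*\delta_X\|=O(\ell^{-\infty}).
\label{row}
\end{equation}
For this purpose we may delete the blocks of $U$ with $|y-y'|>\rho$, and multiply
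it by a factor $1-O(\ell^{-\infty})$ so that it remains a contraction. We may also
delete the blocks of $\chi_\beta-\Pi$ outside $|y|,|y'|\le\rho$. Since $q\le\ell$, this
changes $G$ in norm, and $[U_\xi,\chi_\beta]$ in trace norm, by $O(\ell^{-\infty})$.

\textit{Most boxes are opaque.}
Let $\Lambda=[-\ell,\ell]$ and $G_\Lambda=(1-\lambda1_\Lambda U_\xi1_\Lambda)^{-1}$. Let
$Z_0$ project on $|y|\le\rho$, and $Z_\pm$ on $\ell-\rho<\pm y\le\ell$. For
$1\le i\le r=\lfloor\ell/(20\rho)\rfloor$, let $\chi_i$ be the cutoff belonging to
$\mathsf{T}^{10i\rho}\xi$, translated to $y=10i\rho$. The commutator
$J_i=[U_\xi,\chi_i]$ is supported within $2\rho$ of that point. We have
\[
(1-\chi_i)G_\Lambda Z_+=\lambda G_\Lambda J_iG_\Lambda Z_+,\qquad
Z_0=Z_0(1-\chi_1),\qquad J_i=J_i(1-\chi_{i+1}).
\]
Hence $Z_0G_\Lambda Z_+=\lambda^rZ_0G_\Lambda J_1G_\Lambda\cdots J_rG_\Lambda Z_+$. By
polar decomposition, $J_i=e^{-i\vartheta}A_i^*B_i$, where $A_i$ and $B_i$ are
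independent of $\vartheta$, have bounded norms, and satisfy
$\|A_i\|_2^2=\|B_i\|_2^2=\|J_i\|_1$. Thus
\[
\|Z_0G_\Lambda Z_+\|\le C\epsilon^{-2}\prod_{i=1}^{r-1}t_i,\qquad
t_i=\|B_iG_\Lambda A_{i+1}^*\|.
\]

Kolmogorov's inequality \cite{Zygmund} states that the conjugate function
$\tilde f$ of a real function $f$ satisfies
$\int|\tilde f|^{1/2}\le C(\int|f|)^{1/2}$. It holds for functions with values in a
Euclidean space of any dimension, with an absolute constant, as is seen by
pairing with a Gaussian vector and averaging. For any matrix $B$, the function
$BG_\Lambda B^*$ is analytic in $\lambda e^{-i\vartheta}$ in the unit disk, has
nonnegative real part, and equals $BB^*$ at the origin. The trace norm of its
real part therefore has average $\|B\|_2^2$, and
$\int\|BG_\Lambda B^*\|_2^{1/2}d\vartheta\le C\|B\|_2$. We take for $B$ the block
column formed by $B_i$ and $A_{i+1}$, and integrate over $\beta$. Since $\mathsf{T}$
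preserves the measure, we obtain $\int t_i^{1/2}d\xi\le C\sqrt{c_0}$ with an absolute
$C$. We fix $c_0$ so that this is at most $1/20$.

Outside a set of measure $1/10$, the arithmetic mean of the $t_i^{1/2}$ is then at
most $1/2$, so that $\prod t_i\le4^{1-r}$. The same argument applies to $Z_-$. For
large $\ell$ we conclude that
\begin{equation}
\|Z_0G_\Lambda(Z_++Z_-)\|_2^2<2^{-r}
\label{opaque}
\end{equation}
on a set of $\xi$ of measure at least $4/5$.

\textit{Every long interval contains an opaque box.}
Multiply the difference between the two sides of Eq.~(\ref{opaque}) by
$|\det G_\Lambda|^{-2}$. By Cramer's rule, the result is a real trigonometric
polynomial in $\xi$. Up to a monomial, it is a polynomial $p$ of degree at most
$D=C\ell^3$ in each of $e^{i\vartheta}$ and $e^{i\beta}$. A polynomial $f$ of degree
at most $D$ in one variable satisfies $|f'|\le16D^4|f|$ at distance at least
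$1/(16D^3)$ from its roots. We apply this in each variable to $p$ and to all its
partial derivatives, at most $(D+1)^2$ polynomials in total. This excludes a set of
measure at most $1/2$. Hence there is a point at which Eq.~(\ref{opaque}) holds
and $|\partial^\nu p|\le(16D^4)^{|\nu|}|p|$ for all $\nu$. By Taylor's formula, $p$
has no zero in a ball of radius $\varrho=\ell^{-12}/C$ around this point, so
Eq.~(\ref{opaque}) holds throughout the ball.

For every nonzero integer vector $\nu$, the Diophantine condition gives
\[
\Big|\sum_{a=0}^{L-1}e^{i\nu\cdot\mathsf{T}^a\xi}\Big|\le C|\nu|^2L^{5/6},
\]
uniformly in $\xi$. For a linear phase this is a geometric sum, and for a
quadratic phase it follows from van der Corput's inequality with $L^{1/3}$
shifts. The average along the orbit of a smooth bump of unit mass, supported in
the ball, is therefore $1+O(\varrho^{-4}L^{-1/6})$. Thus every interval of length
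$C\ell^{288}$ contains a translate of $\Lambda$ on which $U$ satisfies
Eq.~(\ref{opaque}).

Choose such a box between $X$ and one end of $\cI$. Let $Q$ project on the sites
beyond that end, and $Q'$ on all sites on the same side of $Z_0$ as $X$. The
resolvent identity gives
\[
Z_0GQ=\lambda Z_0G_\Lambda(Z_++Z_-)U(1-1_\Lambda)GQ,\qquad
Q'GQ=\lambda(1-\lambda Q'UQ')^{-1}Q'UZ_0GQ .
\]
Hence $\|Q'GQ\|\le2^{-r/2}\epsilon^{-2}$. Doing this at both ends proves
Eq.~(\ref{row}).

\textit{The mode.}
We return to the original $U$ and put $f=1_\cI G^*\delta_X$, $v=f/\|f\|$. By
Eq.~(\ref{row}), $1/3\le\|f\|\le1/\epsilon$ and $\|(1-zU^*)f\|\le3$. Thus
$|\langle v,(U-z)v\rangle|\le3/\|f\|$. On the other hand,
\[
|u(X)|=|\langle G^*\delta_X,(1-\lambda U)u\rangle|
\le\|f\|\left(\|1_\cI(U-z)u\|+2\epsilon\|u\|\right).
\]
The product of the last two inequalities gives Eq.~(\ref{mode}).
\epf

\section{Periodic Kicked Rotor}
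\label{sec:per}

We now apply these results to $U_\beta=\UK e^{-i\beta n}$, with $s$ Diophantine and
$\Pi$ the projection on $n>0$. This is case (i) above. The starting point is the
bound
\begin{equation}
\int\cE_m(\beta)\,d\beta\le Cm .
\label{sum1}
\end{equation}
It comes from analyticity in $\beta$, in the manner of Herman's subharmonicity
argument \cite{Herman} and of Denisov's estimates for evolution equations with a
generic coupling constant \cite{Denisov}.

To derive it, we restrict $V$ to $|n|\le N$ and consider
\[
\tau(\beta)=e^{im\beta\,\mathrm{Tr}(\bP n)}\det(\bP U_\beta^m\bP).
\]
In the exterior power of order $\mathrm{rank}\,\bP$, this is the return amplitude
of the state in which all sites $n\le0$ are filled. That state is the unique one of
lowest total momentum. Hence $\tau$ is a polynomial in $e^{-i\beta}$ with constant
term $[\det(\bP\UK\bP)]^m$. Jensen's inequality and Eq.~(\ref{det}) give
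\[
\int\cE_m\,d\beta\le-2m\log\det(1-K^*K),\qquad K=\Pi e^{-iV}\bP .
\]
As $N\to\infty$, $K$ converges in Hilbert--Schmidt norm, by dominated convergence
of its entries. The limit has norm less than one, because a Toeplitz operator
with a continuous nonvanishing symbol of winding number zero, here $e^{-iV}$, is
invertible \cite{BS}. The right side is therefore at most $Cm$ for large $N$.
Lower semicontinuity and Fatou's lemma prove Eq.~(\ref{sum1}).

Next we check the hypothesis of Lemma~\ref{l:flux}. Fix $m$ and let $\chi_a$ be
the average (\ref{avg}) for the cut $n>a$. By translation,
\[
\|[U_\beta,\chi_a]\|_1=\|D_m(\beta+2sa)\|_1/m ,
\]
and $D_m(\beta)$ is continuous in trace norm. We choose $a_\pm\to\pm\infty$ with
$2sa_\pm\to0$ modulo $2\pi$. The operators $F=\chi_{a_-}-\chi_{a_+}$ have finite rank,
lie between $0$ and $1$, and converge strongly to the identity. They satisfy
$\limsup\|[U_\beta,F]\|_1\le2\|D_m(\beta)\|_1/m$. A diagonal sequence in $m$ provides
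the required $F_j$.

Consequently $\cE_m(\beta)/m\to\infty$ whenever $g(\beta)>0$. By Eq.~(\ref{sum1}) and
Fatou's lemma, \textit{the flux vanishes for almost every $\beta$}, whatever the
strength of the kicks.

This has two consequences. First, $\int\|D_m\|_1d\beta/m\to0$ by dominated
convergence. The cutoff (\ref{avg}) then satisfies Eqs.~(\ref{hyp1}) and
(\ref{hyp2}) for a large fixed $m$, so that Lemma~\ref{l:bar} holds for $\UK$.
Second, we can repeat the construction of $F$ at $\beta=0$, letting $2sa_\pm$ tend
to a point at which the flux vanishes. This gives finite rank operators $f_j$ with
\begin{equation}
0\le f_j\le1,\qquad f_j\to1\ \text{strongly},\qquad\|[\UK,f_j]\|_1\to0 .
\label{fj}
\end{equation}

\section{Multi-frequency driving}
\label{sec:multi}

We return to the full map (\ref{map}), with any $d$. At momenta of order $N$ it
differs from $\Uc$ by $O(1/N)$. This is not small enough to be neglected for long
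times. However, we show in this section that a solution can cross a suitable
band of momenta only by way of two separate resonances of $\Uc$, and that these
can be excluded.

Let $N$ be a power of two, and put $\Delta=N^{1/(8d+24)}$ and $L=\sqrt\Delta$. The
\textit{segment} centered at $(n_0,k_0)$ is the set $\{|n-n_0|\le L,\ k=k_0\}$. We
call $N$ \textit{resonant} if there are two segments which carry
$N^{-1/4}$-modes of $\Uc$ at the same $z$, and whose centers satisfy
$||n|-N|\le\Delta$ and are at a distance between $\Delta/4$ and $\Delta$.

Up to translations in $k$, there are at most $C\Delta^{d+2}$ such pairs. We double
the length of the segments and apply Lemma~\ref{l:res} with $W=0$. If the segments
differ in some $k_j$, then $b/a=1$. Otherwise we use $n^2$, for which $a$ and $b$ are
both of order $N\Delta$. Hence $N$ is resonant on a set of parameters of measure at
most $C\Delta^{d+2}L^2N^{-1/4}=CN^{-1/8}$. By the Borel--Cantelli lemma, for almost
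every $(s,\alpha)$ only finitely many $N$ are resonant. We consider such
parameters from now on, with $s$ Diophantine.

\begin{lemma}\label{l:band}
Let $M\ge1$ be an integer and let $N\ge N_0(M)$ be a power of two. Suppose that
$|\Psi(X)|\le\br{X}^2$ everywhere and that, for some $|z|=1$,
$|(U-z)\Psi|\le|\Psi|/N$ at all sites with $|n|\ge N/2$. Then no chain of sites of
\[
\mathcal{S}=\{X:\ |X|\le N^M,\ |\Psi(X)|\ge N^{-M}\},
\]
with steps of length at most $L$, joins $|n|\le3N/4$ to $|n|\ge5N/4$.
\end{lemma}

\pf
Let $X\in\mathcal{S}$ satisfy $||n|-N|\le\Delta$, and let $\mu_j$ be the maximum of
$|\Psi|$ within distance $3jL$ of $X$. We have $N^{-M}\le\mu_j\le N^{3M}$ for
$j\le16M+1$. Hence $\mu_{j+1}\le N^{1/4}\mu_j$ for some $j\le16M$. Let $X'=(n',k')$ be a
site at which $\mu_j$ is attained, and let $u$ be the restriction of $\Psi$ to
$\{|n-n'|\le2L,\ k=k'\}$. Since $U-\Uc\in\cA_1$, on the segment centered at $X'$ we
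have
\[
|(\Uc-z)u|\le C\mu_{j+1}/N+O(N^{-\infty})\le CN^{-3/4}|u(X')| .
\]
Also $\|u\|\le CL^{1/2}N^{1/4}|u(X')|$. We apply Lemma~\ref{l:bar} to $\UK$ at the
point $ze^{i\alpha\cdot k'}$, with $\ell=\lfloor L^{1/300}\rfloor$ and a large exponent.
It provides a unit vector $v$ on that segment with
\[
\|(\Uc-z)v\|^2\le CL^{1/2}N^{-3/4}\le N^{-1/2}.
\]
Thus there is a segment, centered within $48ML$ of $X$, which carries an
$N^{-1/4}$-mode of $\Uc$ at $z$.

A crossing chain contains a site with $||n|-N|\le L$, and another site at a
distance between $\Delta/2$ and $\Delta/2+L$ from the first. Since $48ML=o(\Delta)$, the
two corresponding segments would make $N$ resonant.
\epf

We use the lemma as follows. Fix $\delta\in(0,1/2)$, $p\ge1$ and $M\ge1$, and let $R$ be
large. A \textit{cluster} is a connected component of
$\{|X|\le R^p,\ |\Psi(X)|\ge R^{-M}\}$, where two sites are neighbors if their
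distance is at most $\rho=R^{\delta/(16d+48)}$. Lemma~\ref{l:band}, with an exponent
at least $\max(p,M)/\delta$, shows that no cluster joins $|n|\le3N/4$ to
$|n|\ge5N/4$, for any power of two $N\ge R^\delta$ at which its hypotheses hold.

Moreover, a cluster $\mathcal{C}$ can be cut out with a small error. If
$(U-\zeta)\Psi=0$ within distance $\rho$ of $\mathcal{C}$, for some $|\zeta|\le2$, then
$u=1_\mathcal{C}\Psi$ satisfies
\begin{equation}
|(U-\zeta)u|\le CR^{-M}\quad\text{at all sites with }|X|\le R^p/2 .
\label{cluster}
\end{equation}
Indeed, consider the ball of radius $\rho/2$ around such a site. If it misses
$\mathcal{C}$, then $u=0$ on it. If it meets $\mathcal{C}$, it meets no other cluster,
and $|u-\Psi|\le R^{-M}$ on it. The sites outside the ball contribute
$O(R^{-\infty})$.

\medskip
\noindent\textit{Proof of Theorem~\ref{th:2}.}
Repeated commutators of $U$ with the coordinates are bounded. The Leibniz rule
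then gives, for every $j$ and for $G=(1-\lambda U)^{-1}$ with $|\lambda|=1-1/R$,
\begin{equation}
|U^m(X,Y)|\le C_j\br{m}^j\br{X-Y}^{-j},\qquad
|G(X,Y)|\le C_jR^{j+1}\br{X-Y}^{-j}.
\label{ball}
\end{equation}
Let $N$ be the power of two in $[R^\delta,2R^\delta)$, let $|Y|\le N/4$, and put
$\Psi=G\delta_Y/R$. Then $|\Psi|\le1$, and $(U-1/\lambda)\Psi=0$ except at $Y$. The
hypotheses of Lemma~\ref{l:band} hold with $z=|\lambda|/\lambda$.

Take $p=3$ and consider a site $X$ with $|n|\ge2N$ and $|X|\le R^2$. Either
$|\Psi(X)|<R^{-M}$, or $X$ belongs to a cluster contained in $|n|>3N/4$. In the
second case we write $u=G(1-\lambda U)u$, and Eqs.~(\ref{cluster}) and (\ref{ball})
give $|\Psi(X)|\le CR^{d+3-M}$. As $M$ is arbitrary, $G(X,Y)=O(R^{-\infty})$,
uniformly in the argument of $\lambda$. Cauchy's formula with $R=m$ now gives
$U^m(X,Y)=O(m^{-\infty})$.

A smooth initial state defines a vector $\Psi_0$, supported on $k=0$, whose part on
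$|Y|>N/4$ has norm $O(m^{-\infty})$. Using Eq.~(\ref{ball}) for $|X|>m^2$, we obtain
\[
\sum_{X:\,|n|\ge4m^\delta}\br{X}^r|(U^m\Psi_0)(X)|\le C .
\]
So, for every $x$, the momenta $|n|\ge4m^\delta$ make a bounded contribution to
$\|P^r\psi(m)\|$. The other momenta contribute at most $Cm^{\delta r}$, by
unitarity. Within one period, Sobolev norms change by a bounded factor. Since
$\delta$ is arbitrary, the theorem follows.
\epf

\section{Two-frequency driving}
\label{sec:two}

For $d=1$ the motion can also be confined in the $k$ direction. Throughout this
section $\Pi$ projects on $k>0$. For fixed $s$, the analog of Eq.~(\ref{sum1}) is
\begin{equation}
\int_{-\infty}^{\infty}\frac{\cE_m(\alpha)}{1+\alpha^2}\,d\alpha\le Cm .
\label{sum2}
\end{equation}
Its derivation needs more care, because the cut is now infinitely long.

We restrict $V$ and $h(t)$ to the square $|X|\le N$. All constants below are
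independent of $N$. Let $\Phi(t)$ now denote the propagator including the kicks, and
put
\[
\tau(t,\alpha)=e^{i\alpha t\,\mathrm{Tr}(\bP k)}\det(\bP\Phi(t)\bP).
\]
This function is entire in $\alpha$. In the exterior power of order
$\mathrm{rank}\,\bP$, the total $k$ is at least $\mathrm{Tr}(\bP k)$. Hence $\tau$ is a
matrix element of a contraction when $\mathrm{Im}\,\alpha\le0$, and for $b>0$
\[
\log|\tau(m,-ib)|\le\frac b\pi\int\frac{\log|\tau(m,\alpha)|}{\alpha^2+b^2}\,d\alpha .
\]
By Eq.~(\ref{det}) and lower semicontinuity, it is enough to show that
$\log|\tau(m,-ib)|\ge-Cm$ for $b=1+8\sup_t\|w(t)\|$, with the norm taken before
the restriction.

At $\alpha=-ib$, consider $Z=\Pi\Phi\bP(\bP\Phi\bP)^{-1}$, which vanishes at $t=0$. A kick
commutes with $\Pi$, so it changes neither $|\tau|$ nor the norms of $Z$. Between
kicks,
\begin{equation}
\dot Z=-\mathcal{L}Z-i(w_++\mathcal{R}),\qquad
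\frac{d}{dt}\log|\tau|=\mathrm{Im}\,\Tr(w_+^*Z).
\label{ricc}
\end{equation}
Here $w_+=\Pi w\bP$ and $\mathcal{R}=\Pi wZ-Zw\bP-ZwZ$, while
$\mathcal{L}Z=[bk+isn^2,Z]$ multiplies the entry $(X,X')$ by
$\gamma=b(k-k')+is(n^2-n'^2)$. As $k\ge1$ and $k'\le0$, the map $e^{-t\mathcal{L}}$
contracts both $\|\cdot\|$ and $\|\cdot\|_2$ by $e^{-bt}$. While $\|Z\|\le1$ we have
$\|w_++\mathcal{R}\|\le b/2$, and therefore $\|Z\|\le1/2$. Thus this bound holds at all
times, $\tau$ never vanishes, and $\|\mathcal{R}\|_2\le(b/2)\|Z\|_2$.

On the period that follows the $j$th kick,
\begin{equation}
Z(t)=e^{-(t-j)\mathcal{L}}Z(j)-i\int_j^te^{-(t-t')\mathcal{L}}\mathcal{R}(t')\,dt'-iZ_1(t),
\qquad Z_1(t)=\int_j^te^{-(t-t')\mathcal{L}}w_+(t')\,dt' .
\label{duh}
\end{equation}
An integration by parts shows that the entries of $Z_1$ are
$O(\br{X-X'}^{-M}/|\gamma|)$ for every $M$. They vanish unless $k>0\ge k'$ and
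$n\ne n'$. Furthermore $|\gamma|\ge1$, and $|\gamma|\ge s|n|$ if $n'\ne\pm n$. It follows
that
\begin{equation}
\sum_{X,X'}(k-k')|Z_1(X,X')|^2\le C .
\label{Z1}
\end{equation}
Iterating Eq.~(\ref{duh}) over the periods gives
$\sup\|Z\|_2\le C+\frac12\sup\|Z\|_2$. Hence $\|Z\|_2$ and $\|\mathcal{R}\|_2$ are bounded
by a constant.

We now insert Eq.~(\ref{duh}) in the second of Eqs.~(\ref{ricc}) and integrate over
one period. The first two terms give scalar products of $Z(j)$ and of
$\mathcal{R}(t')$ with operators $\int_{t'}^{j+1}e^{-(t-t')\mathcal{L}^*}w_+(t)\,dt$. These
operators have bounded Hilbert--Schmidt norm, by the same integration by parts.
For the last term, $\dot Z_1=-\mathcal{L}Z_1+w_+$ implies
\[
\mathrm{Re}\,\Tr(w_+^*Z_1)=\frac12\frac{d}{dt}\|Z_1\|_2^2
+b\sum_{X,X'}(k-k')|Z_1(X,X')|^2 ,
\]
whose integral is bounded by Eq.~(\ref{Z1}). So $\log|\tau|$ changes by at most $C$
in each period, and Eq.~(\ref{sum2}) is proved.

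The flux is defined in the frame of Lemma~\ref{l:frame}. Let $U'=\Omega U\Omega^*$.
Since $U'-\Uc\in\cA_2$, the entries of $[U',\Pi]$ are absolutely summable. Hence $U'$
has trace class transfers $D'_m$ and a finite flux $g$. Fix $m$, let $\chi_a$ be the
average (\ref{avg}) for $U'$ and the cut $k>a$, and let $\Sigma_a$ project on the strip
$-a<k\le a$. With $f_j$ from Eq.~(\ref{fj}), acting on the variable $n$, we set
\[
F=\chi_{-a}-\chi_a-\Sigma_a(1-f_j).
\]
This operator is of trace class, because $\chi_{-a}-\chi_a-\Sigma_a$ is of trace class
and $\Sigma_af_j$ has finite rank. A translation in $k$ multiplies $U'$ by a phase, so
$\|[U',\chi_{\pm a}]\|_1=\|D'_m\|_1/m$. The remaining commutator is
\[
[U',\Sigma_a(1-f_j)]=-\Sigma_ae^{-i\alpha k}[\UK,f_j]+[U'-\Uc,\Sigma_a(1-f_j)] .
\]
It tends to zero in trace norm as $j\to\infty$, by Eq.~(\ref{fj}) and because
$(U'-\Uc)\Sigma_a$ and $\Sigma_a(U'-\Uc)$ are of trace class. Letting $j$, $a$ and $m$
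tend to infinity, in this order, verifies the hypothesis of Lemma~\ref{l:flux}.

The operator $\Omega^*\Pi\Omega-\Pi$ is Hilbert--Schmidt, so $\Omega^*D'_m\Omega-D_m$
has bounded Hilbert--Schmidt norm. By Lemma~\ref{l:flux}, at least $gm-o(m)$
singular values of $D_m$ then exceed $1-2\eta$. If $g>0$, it follows that
$\cE_m/m\to\infty$. By Eq.~(\ref{sum2}) and the theorems of Fatou and Fubini,
\textit{the flux in the $k$ direction vanishes for almost every $(s,\alpha)$}.

We take such parameters, with $\alpha$ Diophantine. For a large fixed $m$, the cutoff
$\chi=\Omega^*\chi_0\Omega$ satisfies $\|[U,\chi]\|_1\le c_0/2$. Since
$\Omega U^j-\Uc^j\in\cA_1$, the entries of $\chi-\Pi$ are bounded by
$C_M\br{n}^{-1}\br{n-n'}^{-M}(\br{k}+\br{k'})^{-M}$. Let $Q$ project on $|n|\le N_1$, or
on $N_1\le|n|\le N_2$. Then $\|(1-Q)\chi Q\|_1\le C/N_1$, and so
\[
\|[QUQ,Q\chi Q]\|_1\le\|[U,\chi]\|_1+2\|(1-Q)\chi Q\|_1\le c_0
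\]
for large $N_1$. Therefore Lemma~\ref{l:bar}, in case (ii), holds for all these
restrictions $QUQ$, with uniform constants. Together with the barriers in
momentum, this prevents a solution from being appreciable at two distant sites.

\begin{lemma}\label{l:two}
Let $\delta=1/600$. For almost every $(s,\alpha)$ and every $M_0$ there is an $R_0$
with the following property. If $U\Psi=z\Psi$ with $|z|=1$, and
$|\Psi(X')|\le\br{X'}^2$ at all sites, then
\[
\min(|\Psi(X)|,|\Psi(Y)|)<R^{-M_0}\quad\text{whenever}\quad
|X|=R\ge R_0,\ \ |Y|\le R^\delta/2 .
\]
\end{lemma}

\pf
Let $p=302$ and let $N$ be the power of two in $[R^\delta,2R^\delta)$. With each site
$X=(n_X,k_X)$ we associate the sets $\Lambda_1=\{|n|\le3N,\ |k|\le R/4\}$ and
\[
\Lambda_2=\begin{cases}
\{|n|\le41N,\ |k-k_X|\le R/4\}&\text{if }|n_X|\le16N,\\
\{5N\le|n|\le6R,\ |k|\le R^p\}&\text{if }|n_X|>16N .
\end{cases}
\]
For large $R$, the two sets are separated in $k$ in the first case, where
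$|k_X|=R$, and in $n^2$ in the second. By Lemma~\ref{l:res}, the spectra of
$U^{\Lambda_1}$ and $U^{\Lambda_2}$ come within $R^{-p-10}$ of each other only on a set
of parameters of measure $O(R^{-5})$. This is summable over $X\in\mathbb{Z}^2$. Hence,
for almost every $(s,\alpha)$, it happens for finitely many $X$ only.

Suppose now that $R$ is large and that both values of $|\Psi|$ are at least
$R^{-M_0}$. We form the clusters of Section~\ref{sec:multi}, with
$M=M_0+3p+30$. By Lemma~\ref{l:band} at the scale $N$, the cluster of $Y$ lies in
$|n|\le2N$. In the first case the cluster of $X$ lies in $|n|\le40N$, by the same lemma
at the scale $32N$. In the second case it lies in $6N\le|n|\le5R$, by the lemma at
the scale $8N$ and at the power of two in $[2R,4R)$.

For each of the two clusters $\mathcal{C}$, let $Q$ project on the range of momenta
just found. We apply Lemma~\ref{l:bar} to $QUQ$ and $u=1_\mathcal{C}\Psi$, at the site
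$Y$ or $X$. We take $\ell=81N$, for which $\ell^{300}\le C\sqrt R$, except for the range
$6N\le|n|\le5R$, where we take $\ell=11R$. In all cases the sites of $\cI$ satisfy
$|X'|\le R^p/2$. Equation~(\ref{cluster}) gives $\|1_\cI Q(U-z)u\|\le CR^{p-M}$, and
$\|u\|\le CR^{3p}$. With a large enough exponent, Eq.~(\ref{mode}) therefore
produces an $R^{-p-11}$-mode of $U$ at $z$.

The two modes are supported in $\Lambda_1$ and in $\Lambda_2$, at distance at least $N$
from the complements. Thus both $U^{\Lambda_1}$ and $U^{\Lambda_2}$ have an eigenvalue
within $2R^{-p-11}$ of $z$, which was excluded above.
\epf

\noindent\textit{Proof of Theorem~\ref{th:1}.}
Let $\mu_{XY}$ be the spectral measure of $U$ for the vectors $\delta_X$ and
$\delta_Y$. Put $\mu=\sum_X\br{X}^{-4}\mu_{XX}$, which is a finite measure, and
$\phi_z(X,Y)=d\mu_{XY}/d\mu$. For $\mu$-almost every $z$, the kernel $\phi_z$ is
positive semidefinite, $\phi_z(X,X)\le\br{X}^4$, and its columns solve
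$U\Psi=z\Psi$. Lemma~\ref{l:two} applies to $\Psi=\phi_z(\cdot,Y)/\br{Y}^2$. It shows
that either $|\phi_z(X,Y)|$ or $\phi_z(Y,Y)$ is at most $\br{Y}^2R^{-M_0}$. Since
$|\phi_z(X,Y)|^2\le\phi_z(X,X)\phi_z(Y,Y)$, in both cases
$|\phi_z(X,Y)|\le CR^{3-M_0/2}$.

We integrate over $z$, and use the bound $|U^m(X,Y)|\le1$ for the pairs of sites
not covered by the lemma. This gives, for every $M$,
\begin{equation}
\sup_m|U^m(X,Y)|\le C_M\br{Y}^{600M}\br{X}^{-M}.
\label{DL}
\end{equation}
Hence the orbit $U^m\Psi_0$ of every rapidly decreasing $\Psi_0$ is rapidly
decreasing, uniformly in $m$. Such an orbit is precompact, so $\Psi_0$ lies in the
pure point subspace \cite{EV}. These vectors are dense, and therefore the
spectrum is pure point.

For a smooth initial state and any phase $x$,
\[
\psi(m)=\sum_{n,k}(U^m\Psi_0)(n,k)\,e^{in\theta+ik(x+\alpha m)} .
\]
By Eq.~(\ref{DL}), this series and all its $\theta$-derivatives converge uniformly
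in $m$. Thus $\|P^r\psi(m)\|$ is bounded, and the bound extends to the times
between kicks as before. Each term of the series is almost periodic in $m$,
because the spectrum is pure point, and so is the sum.
\epf

\section{Conclusions}
\label{sec:concl}

We have proved that a smooth incommensurate force, added to the Kicked Rotor,
does not destroy DL. This holds for every strength of the kicks and of the force,
and for almost every pair of periods. With several additional frequencies we have
shown that no diffusion, normal or anomalous, takes place.

These results bear on the classification proposed in \cite{Abal} in three ways.
First, the persistence of DL for two smooth trains is the case $V=0$ of
Theorem~\ref{th:1}. Second, it is enough that one of the trains be smooth. The
count of harmonics that leads to a localization time $\sigma^{-2}$ becomes infinite
when one of the widths is zero, and yet the energy is bounded and the response has
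a discrete frequency spectrum. Third, the presence of exactly one impulsive
frequency does not by itself produce a transition, since in the additive system
(\ref{ham}) there is no critical strength.

Our proof does not cover two trains of delta kicks, nor kicks with a modulated
strength. In those systems the second frequency does not decouple at high
momentum, so Lemma~\ref{l:frame} is not available. The proof also gives no
estimate of the localization time or of the saturation energy. Whether the
energy remains bounded for $d\ge2$ is left open.

\begin{thebibliography}{99}

\bibitem{CCI79} G. Casati, B.V. Chirikov, F.M. Izrailev and J. Ford, Lect. Notes
Phys. \textbf{93}, 334 (1979).

\bibitem{FGP82} S. Fishman, D.R. Grempel and R.E. Prange, Phys. Rev. Lett.
\textbf{49}, 509 (1982).

\bibitem{Izrailev} F.M. Izrailev, Phys. Rep. \textbf{196}, 299 (1990).

\bibitem{Ringot} J. Ringot, P. Szriftgiser, J.C. Garreau and D. Delande, Phys.
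Rev. Lett. \textbf{85}, 2741 (2000).

\bibitem{CGS89} G. Casati, I. Guarneri and D.L. Shepelyansky, Phys. Rev. Lett.
\textbf{62}, 345 (1989).

\bibitem{Abal} G. Abal, R. Donangelo, A. Romanelli, A.C. Sicardi Schifino and
R. Siri, \textit{Dynamical Localization in Quasi-Periodic Driven Systems},
arXiv:nlin/0111036 (2001).

\bibitem{Bou02} J. Bourgain, Ann. Math. \textbf{156}, 249 (2002).

\bibitem{ShiWen} Y. Shi and L. Wen, \textit{All coupling Anderson localization in
the quantum kicked rotor model}, arXiv:2611.18320 (2026).

\bibitem{skew} \textit{All coupling localization for quadratic skew-shift
Schr\"odinger operators}, arXiv:2612.36474 (2026).

\bibitem{BG01} D. Bambusi and S. Graffi, Commun. Math. Phys. \textbf{219}, 465
(2001).

\bibitem{EK09} L.H. Eliasson and S.B. Kuksin, Commun. Math. Phys. \textbf{286},
125 (2009).

\bibitem{Bou99a} J. Bourgain, Commun. Math. Phys. \textbf{204}, 207 (1999).

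\bibitem{Bou99b} J. Bourgain, J. Anal. Math. \textbf{77}, 315 (1999).

\bibitem{Howland} J.S. Howland, Ann. Inst. H. Poincar\'e Phys. Th\'eor.
\textbf{50}, 325 (1989).

\bibitem{BG00} J. Bourgain and M. Goldstein, Ann. Math. \textbf{152}, 835 (2000).

\bibitem{Kato} T. Kato, \textit{Perturbation Theory for Linear Operators},
Chap.~II, Springer (1966).

\bibitem{Remling} C. Remling, Ann. Math. \textbf{174}, 125 (2011).

\bibitem{Voiculescu} D. Voiculescu, J. Operator Theory \textbf{2}, 3 (1979).

\bibitem{Landau} H.J. Landau, Acta Math. \textbf{117}, 37 (1967).

\bibitem{AENSS} M. Aizenman, A. Elgart, S. Naboko, J.H. Schenker and G. Stolz,
Invent. Math. \textbf{163}, 343 (2006).

\bibitem{JL} S. Jitomirskaya and W. Liu, \textit{Upper bounds on transport
exponents for long range operators}, arXiv:2104.13145 (2021).

\bibitem{Zygmund} A. Zygmund, \textit{Trigonometric Series}, Vol.~I, Chap.~VII,
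Cambridge University Press (1959).

\bibitem{Herman} M.R. Herman, Comment. Math. Helv. \textbf{58}, 453 (1983).

\bibitem{Denisov} S.A. Denisov, \textit{The generic behavior of solutions to some
evolution equations: asymptotics and Sobolev norms}, arXiv:0908.2419 (2009).

\bibitem{BS} A. B\"ottcher and B. Silbermann, \textit{Analysis of Toeplitz
Operators}, Springer (1990).

\bibitem{EV} V. Enss and K. Veseli\'c, Ann. Inst. H. Poincar\'e A \textbf{39},
159 (1983).

\end{thebibliography}
\end{document}
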